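\documentclass[a4paper,11pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\new}[1]{{\bfseries\upshape #1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\pro}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\m}{\mathfrak{m}}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\tr}{tr}

\title{Tropical convex projective manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\sloppy
\maketitle

\begin{abstract}
We study the structure dual to a degeneration of convex projective structures on a closed $n$-manifold $M$ with hyperbolic fundamental group. At a boundary point with positive systole it is a tropical convex projective structure on $M$ itself: a piecewise flat Finsler metric, locally modelled on tropicalized convex polytopes. It is determined by the limit of the spectral radii, and it is the Gromov--Hausdorff limit of the rescaled Hilbert metrics. Conversely, a representation of $\pi_1(M)$ in $SL_{n+1}$ over a non-archimedean real closed field, with positive systole, comes from real convex projective structures if and only if it preserves a proper convex cone. At an arbitrary boundary point we obtain the same local models over the thick part of the building, and a bound on the dimension of stabilizers. As a consequence every ideal point of a curve of structures has a dual complex, whose maximal cells of dimension $d<n$ are stabilized by fundamental groups of closed convex projective $(n-d)$-manifolds.
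\end{abstract}

\section{Introduction}

Fix a smooth aspherical manifold $M$ of dimension $n\geq2$, closed and oriented, whose fundamental group $\Gamma$ is Gromov-hyperbolic. Alessandrini \cite{A2} compactified the space of marked convex projective structures on $M$. In \cite{A3} he proved that each boundary point is the length spectrum of an action of $\Gamma$ on the building of $SL_{n+1}(\F)$, for a non-archimedean real closed field $\F$, and he gave this building the structure of a tropical projective space. He then constructed an equivariant map from $\widetilde M$ to the building and asked which dual structure it induces on $M$. The model is the measured lamination dual to an action on a real tree, as in the theory begun in \cite{MS84}. Burger, Iozzi, Parreau and Pozzetti \cite{BIPP23} pose the corresponding problem for the real spectrum compactification.

Much is known for $n=2$. Parreau \cite{Pa22} found invariant complexes in the building by means of Fock--Goncharov coordinates. Ouyang and Tamburelli \cite{OT21}, Loftin, Tamburelli and Wolf \cite{LTW}, and Reid \cite{Re26} described limits by means of cubic differentials. The boundary points with positive systole were singled out in \cite{BIPP21}. These methods are specific to surfaces. In higher dimension Nie \cite{Ni15} studied the degeneration of simplex reflection groups. Flamm and Parreau \cite{FP25} identified ultralimits of Hilbert geometries with Hilbert geometries over $\F$, and computed those of integral polytopes.

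We answer Alessandrini's question, in every dimension, at the boundary points with positive systole, that is, those whose length spectrum is bounded away from zero on $\Gamma\setminus\{1\}$. The dual structure is then a \emph{tropical convex projective structure on $M$}, a piecewise flat Finsler metric locally isometric to the tropicalization of a convex polytope. It is determined by the limit of the spectral radii, and the rescaled Hilbert metrics converge to it (theorem \ref{teo:main}). There is a converse, in the spirit of Skora's theorem \cite{Sk96}: a representation over $\F$ with positive systole is an $\F$-point of the space of convex projective holonomies of $\Gamma$ if and only if it preserves a proper convex cone (theorem \ref{teo:converse}).

For the other boundary points our description is partial. Over the thick part of the building we find a canonical manifold, possibly empty, with the same local models (theorem \ref{teo:local}). We prove that a non-cyclic finitely generated subgroup fixing a $d$-dimensional piece of an apartment has cohomological dimension at most $n-d$, and we identify the case of equality (theorem \ref{teo:stab}). This replaces the smallness of arc stabilizers in real trees. Together these results attach a dual complex to every ideal point of a curve of structures, with no assumption on the systole (theorem \ref{teo:curves}).

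The main idea is the following. The building has dimension $n$, so the equivariant map pushes the fundamental class of $\widetilde M$ to a cycle whose support does not depend on the map. Supports of top-dimensional cycles in buildings were used in this way by Kleiner and Leeb \cite{KL97}. Suppose that $\Gamma$ preserves a cone $C$. The lattices spanned by vectors of $C$ form a tropical subspace, so one equivariant map takes values among them. Another takes values among the lattices whose duals are spanned by elements of $C^*$. The support lies in both images, and this forces the reduction of $C$ at each of its points to be polyhedral.

The paper is organized as follows. Section \ref{sec:def} introduces boundary spectra and tropical convex domains, with examples. In section \ref{sec:core} we construct the support and describe it locally. Section \ref{sec:positive} treats actions with positive systole, and section \ref{sec:stab} treats stabilizers. In section \ref{sec:boundary} we apply these results to the boundary.

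\section{First definitions}\label{sec:def}

\subsection{Boundary spectra}

A convex cone $C$ in a finite-dimensional vector space over an ordered field is \new{proper} if both $C$ and its dual cone $C^*$ span. Our cones contain $0$, and real cones are closed. We write $y\leq y'$ when $y'-y\in C$.

Let $\cD$ be the set of discrete faithful representations $\rho:\Gamma\to SL_{n+1}(\R)$ that preserve a proper cone. If $\Omega$ is the projectivized interior of the cone, $\Omega/\rho(\Gamma)$ is a closed convex projective manifold homotopy equivalent to $M$. The set $\cD$ contains the holonomies of the structures on $M$. It is open and closed in the representation variety \cite{Ko68,Be05}, hence semi-algebraic. Its elements are irreducible \cite{Ve70}, and they send every $\gamma\neq1$ to a proximal matrix \cite{Be04}.

We denote the spectral radius by $\lambda_1$ and put $\ell^+_\rho(\gamma)=\log\lambda_1(\rho(\gamma))$. With every function $\ell^+$ on $\Gamma$ we associate its symmetrization and its \new{systole}:
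$$\ell(\gamma)=\ell^+(\gamma)+\ell^+(\gamma^{-1}),\qquad \inf_{\gamma\neq1}\ell(\gamma).$$
We normalize the Hilbert metric as the logarithm of the cross-ratio, so that $\ell_\rho$ is the translation length in $\Omega$.

A \new{boundary spectrum} is a non-zero pointwise limit $\ell^+=\lim\ell^+_{\rho_k}/s_k$, where $\rho_k\in\cD$ and $s_k\to\infty$. Every point of the boundary considered in \cite{A3} is represented by the symmetrization of a boundary spectrum.

\begin{lemma}\label{lem:base}
Let $\Sigma\subset SL_{n+1}(\R)$ be a finite set preserving a proper cone $C$. Suppose that all products of at most $2^{n+1}$ elements of $\Sigma$ have spectral radius at most $\Lambda$. Then there is an interior point $y$ of $C$ such that, after a change of basis, $(C,y)$ lies in a fixed compact set of pointed proper cones and the elements of $\Sigma$ have norm at most $c(n,|\Sigma|)\Lambda$.
\end{lemma}

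\begin{proof}
By Bochi's inequality \cite{Bo03} the joint spectral radius $r$ of $\Sigma$ is at most $c(n)\Lambda$. Put $a=2|\Sigma|r$, choose an interior point $y_0$, and let $y=\sum_w a^{-|w|}wy_0$, the sum being over all words in $\Sigma$. Then $\sigma y\leq ay$ for $\sigma\in\Sigma$. So $\sigma$ has norm at most $a$ for the norm with unit ball $\{v\mid -y\leq v\leq y\}$. We conclude by Benz\'ecri's theorem \cite{Bz60}, which says that $GL_{n+1}(\R)$ acts cocompactly on the pairs $(C,y)$.
\end{proof}

Throughout, $\F$ is a real closed field containing $\R$, and $\tau:\F\to\R\cup\{-\infty\}$ is a surjection such that $-\tau$ is a valuation and $\tau$ is non-decreasing on $\F_{\geq0}$. The valuation ring is $\cO$ and its maximal ideal is $\m$. We choose elements $t_r>0$ with $\tau(t_r)=r$. We also choose a maximal subfield $\Bbbk\subset\cO$ containing $\R$. It is real closed and maps isomorphically onto $\cO/\m$. We put $V=\F^{n+1}$, and we refer to the Tarski--Seidenberg principle as \new{transfer}.

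For $\rho:\Gamma\to SL(V)$ we put $\ell^+_\rho(\gamma)=\tau(\lambda_1(\rho(\gamma)))$. The extension of $\cD$ to $\F$ is denoted by $\cD_\F$. The next lemma is essentially known, see \cite{A2,FP25}.

\begin{lemma}\label{lem:points}
Every $\rho\in\cD_\F$ preserves a proper cone, and $\ell^+_\rho$ is zero or a boundary spectrum.
\end{lemma}

\begin{proof}
Fix $\gamma_0\neq1$. Let $v$ and $\varphi$ be an eigenvector and an eigencovector for the top eigenvalue of $\rho(\gamma_0)$, with $\varphi(v)=1$. For each $\gamma$ the inequality $\varphi(\rho(\gamma)v)\geq0$ holds on $\cD$, hence on $\cD_\F$. Irreducibility transfers too, so the orbit of $v$ generates a proper cone.

Now take finitely many $\gamma$ and rationals $p_\gamma<\ell^+_\rho(\gamma)<q_\gamma$. For every integer $N$ the inequalities $T>N$ and $T^{p_\gamma}<\lambda_1(\rho(\gamma))<T^{q_\gamma}$ hold with $T=t_1$. By transfer they have a solution $(\rho,T)\in\cD\times\R$.
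\end{proof}

\subsection{Tropical convex domains}

We use the language of semimodules over $\T=(\R\cup\{-\infty\},\max,+)$, as in \cite{A3}. A semimodule $X$ has \new{finite metric} if
$$D(x,y)=\min\{r\in\R\mid y\leq r\odot x\}$$
exists for all non-zero $x,y$. Then $D$ satisfies the triangle inequality, and $d(x,y)=D(x,y)+D(y,x)$ is the tropical Hilbert metric of \cite{A3} on $\pro(X)$. The path $r\mapsto x\oplus r\odot y$ is $1$-Lipschitz, and it is projectively constant on each side of $[-D(x,y),D(y,x)]$, so it is a geodesic. Balls are projective subspaces, and $\pro(X)$ is contractible \cite{A3}. Since $\oplus$ is the supremum, an order isomorphism commuting with scalars is an isomorphism of semimodules.

Let $P$ be a convex $n$-polytope with $m$ facets. For a face $F$, possibly empty or equal to $P$, let $I(F)\subset\{1,\dots,m\}$ be the set of facets containing $F$. The \new{tropicalization} of $P$ is
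$$T(P)=\{a\in\R^m\mid \mbox{every set }\{j\mid a_j\leq r\}\mbox{ is of the form }I(F)\}.$$
The sets $I(F)$ are closed under intersection, so $T(P)$, with a zero added, is a submodule of $\T^m$. Its projective space is the open cone over the barycentric subdivision of $\partial P$, hence homeomorphic to $\R^n$. It is a positive Bergman fan in the sense of \cite{AKW06}. For a simplex it is a tropical projective space of full support, that is, a flat. Polytopes over a real closed field have the same combinatorial types as real ones.

\begin{definition}
A \new{tropical convex domain} of dimension $n$ is a semimodule $X$ with finite metric such that every point of $\pro(X)$ is the center of a ball isomorphic to a ball around the vertex of $\pro(T(P))$, for some $n$-polytope $P$. The group $\Gamma$ \new{divides} $X$ if it acts linearly on $X$, and freely, properly and cocompactly on $\pro(X)$. A \new{tropical convex projective structure} on $M$ is such an action together with an equivariant homeomorphism $\widetilde M\to\pro(X)$.
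\end{definition}

If $\Gamma$ divides $X$, then $\pro(X)$ is a proper metric space by the Hopf--Rinow theorem. The \new{spectrum} of the action is $\ell^+(\gamma)=\lim D(x,\gamma^jx)/j$. By subadditivity $\ell^+(\gamma)\leq D(x,\gamma x)$ for every $x$.

\subsection{Examples}\label{subsec:examples}

Boundary spectra with positive systole exist for $n=2,3,4$. The examples are among the groups studied in \cite{Ni15}, and we give a direct proof. Let $G$ be the Coxeter group whose diagram is a cycle of length $n+1$, with one label $4$ and all other labels $3$. It is the reflection group of a compact hyperbolic simplex. Let $A(t)$ be its symmetric Cartan matrix, with the two entries $-\sqrt2$ replaced by $-\sqrt2\,t$ and $-\sqrt2/t$. The formula $\rho_t(\sigma_i)v_j=v_j-A_{ij}(t)v_i$ defines representations of $G$. Let $\Gamma\subset G$ be a torsion-free orientation-preserving subgroup of finite index. By \cite{Vi71}, $\rho_t|_\Gamma\in\cD$ for $t>0$.

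As $t\to\infty$ the functions $\ell^+_{\rho_t}/\log t$ converge to a function $\ell^+$, with values in $\frac1{(n+1)!}\Z$. Suppose that $\ell(\gamma)=0$. The coefficients of the characteristic polynomials of $\rho_t(\gamma^{\pm1})$ are then Laurent polynomials bounded at $\infty$. They are also bounded at $0$, because $\rho_{1/t}$ is dual to $\rho_t$. So they are constant. Now
$$\det A(t)=2-n-\sqrt2\,(t+1/t)$$
is positive at $t=-1$, and the proper principal minors are those of finite Coxeter groups. Thus $A(-1)$ is positive definite and $\rho_{-1}$ is orthogonal. The eigenvalues of the hyperbolic isometry $\rho_1(\gamma)$ therefore have modulus one, and $\gamma=1$. Hence the systole is positive.

\section{The core of an action on the building}\label{sec:core}

\subsection{Lattices and sectors}

A \new{lattice} is a finitely generated $\cO$-submodule spanning $V$. With the operations $L\oplus L'=L+L'$ and $r\odot L=t_rL$, the lattices and $\{0\}$ form a semimodule with finite metric. Its projective space is the building $B$, denoted by $FP^n(\F)$ in \cite{A3}. A basis $(e_j)$ of $V$ defines an \new{apartment}, the set of classes of the lattices $\bigoplus t_{a_j}\cO e_j$.

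We recall some facts from \cite{A3}. Every finite generating set of a lattice contains a basis. Apartments are isometric to a normed space $\R^n$. Two apartments meet in a polyhedron, with a piecewise linear transition map, so a finite union of apartments is an $n$-dimensional polyhedron (compare \cite{JSY}). For $g\in SL(V)$ the number $D(L,gL)$ is the largest value of $\tau$ on the entries of $g$ in a basis of $L$. Hence the spectrum of the action of $\rho$ on lattices is $\ell^+_\rho$, and $d(x,\rho(\gamma)x)\geq\ell_\rho(\gamma)$ for all $x\in B$.

Put $\bar L=L/\m L$. An ordered basis $(e_j)$ of $L$ defines a flag $E_j=\mathrm{Span}(\bar e_1,\dots,\bar e_j)$ in $\bar L$. It also defines a \new{sector} at $[L]$, the part of its apartment where $a_1\geq\dots\geq a_{n+1}=0$.

\begin{lemma}\label{lem:sectors}
Consider two sectors at $[L]$, with flags $(E_j)$ and $(E'_j)$. Two points of these sectors, with small enough coordinates $a$ and $a'$, coincide if and only if $a=a'$ and $E_j=E'_j$ whenever $a_j>a_{j+1}$.
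\end{lemma}

\begin{proof}
If $L'=\bigoplus t_{a_j}\cO e_j$, the image of $t_{-r}L'\cap L$ in $\bar L$ is spanned by the $\bar e_j$ with $a_j\geq r$. So $L'$ determines $a$ and the stated subspaces. Conversely, if these agree, the transition matrix $g\in GL_{n+1}(\cO)$ has $g_{ij}\in\m$ whenever $a_i<a_j$. For small $a$ this gives $\tau(g_{ij})\leq a_i-a_j$ for all $i,j$, and likewise for $g^{-1}$.
\end{proof}

Thus, near $[L]$, a finite union of apartments is the cone over a finite complex of flags in $\bar L$.

\subsection{Definition}

Let $\rho:\Gamma\to SL(V)$ be a representation. We usually omit $\rho$ from the notation. The \new{thick part} of $B$ is the invariant open set
$$B_+=\{x\in B\mid \inf_{\gamma\neq1}d(x,\gamma x)>0\}.$$
If the systole is positive, then $B_+=B$.

The translates of a compact set $K\subset B$ are locally finite in $B_+$. Indeed, let $4\epsilon$ be the infimum above. If $\gamma K$ meets the $\epsilon$-ball around $x$, then $\gamma^{-1}x$ is within $\epsilon$ of $K$. These points are $4\epsilon$-separated, so they are finite in number.

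Call a continuous equivariant map from $\widetilde M$ to the set of lattices \new{tame} if it sends each compact set into a finite union of apartments. Such maps exist. Given a lattice $L_0$ and an equivariant partition of unity $(p_\gamma)_{\gamma\in\Gamma}$ with compact supports, we can take
\begin{equation}\label{eq:map}
f(x)=\bigoplus_{\gamma}\log p_\gamma(x)\odot\gamma L_0.
\end{equation}
On a compact set, $f(x)$ is generated by multiples of finitely many fixed vectors, and some of these multiples form a basis. For the same reason two tame maps $f,f'$ are joined by the tame homotopy $\log(1-r)\odot f\oplus\log r\odot f'$.

Let $f$ be tame. Choose a compact polyhedron $K$, in a finite union of apartments, that contains the image of a compact fundamental domain. Then $Y=\Gamma K\cap B_+$ is a locally compact polyhedron of dimension at most $n$, and $f:f^{-1}(B_+)\to Y$ is proper. The fundamental class of the open set $f^{-1}(B_+)$ therefore has an image in the locally finite homology $H_n^{lf}(Y;\Z/2)$. As $Y$ has no $(n+1)$-simplices, this image is a well defined simplicial cycle.

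\begin{definition}
The \new{core} $Z\subset B_+$ of $\rho$ is the support of this cycle.
\end{definition}

\begin{proposition}\label{prop:core}
The core is $\Gamma$-invariant, it does not depend on the choices, and it lies in the image of every tame map. If the systole is positive, then $Z/\Gamma$ is compact and non-empty.
\end{proposition}

\begin{proof}
Enlarging $K$ does not change the cycle. A tame homotopy is proper over $B_+$, so any two tame maps give the same cycle when $K$ is large. The cycle is invariant and is carried by the closed subset $f(\widetilde M)\cap B_+$ of $Y$.

If the systole is positive, $Y\to Y/\Gamma$ is a regular covering of a compact polyhedron. It is classified by a map $Y/\Gamma\to M$, whose composition with the map $M\to Y/\Gamma$ induced by $f$ is a homotopy equivalence. So the image of $[M]$ in $H_n(Y/\Gamma;\Z/2)$ is a non-zero cycle, and our cycle is its lift.
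\end{proof}

\subsection{Description}

In the rest of this section $\rho$ preserves a proper cone $C$. For a lattice $L$, let $Q_L\subset\bar L$ be the image of $C\cap L$, and let $Q'_L\subset\bar L^*$ be the image of $C^*\cap L^*$. These are convex cones over $\Bbbk$, and the elements of $Q'_L$ are non-negative on $Q_L$.

\begin{proposition}\label{prop:polytope}
If $[L]\in Z$, then $Q_L$ is the cone over an $n$-polytope, and each of its facets is defined by an element of $Q'_L$. Near $[L]$ the core is the union of the sectors given by the complete flags of faces of $Q_L$.
\end{proposition}

\begin{proof}
In (\ref{eq:map}) we may take $L_0$ generated by vectors of $C$. Then every $f(x)$ is generated by vectors of $C$. We may also do this for the dual representation and the cone $C^*$, and pass to dual lattices. This gives a second tame map. By proposition \ref{prop:core},
\begin{equation}\label{eq:both}
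[L']\in Z\ \Longrightarrow\ C\cap L'\mbox{ generates }L'\mbox{ and }C^*\cap L'^*\mbox{ generates }L'^*.
\end{equation}
In particular $Q_L$ and $Q'_L$ span.

A cycle has constant multiplicity on the interior of each sector near $[L]$. So by lemma \ref{lem:sectors} the core is there a union of sectors, with a finite non-empty set $\mathcal F$ of flags. Each wall lies in an even number of these sectors. Hence, for each flag of $\mathcal F$ and each $j\leq n$, some other flag of $\mathcal F$ differs from it only in the $j$-th subspace.

Take a flag $(E_j)\in\mathcal F$, given by a basis $(e_j)$. For small $\epsilon>0$ apply (\ref{eq:both}) to
$$L'=L+t_\epsilon(\cO e_1+\dots+\cO e_j).$$
The image of $t_{-\epsilon}L'$ in $\bar L$ is $E_j$, and the image of $L'^*$ in $\bar L^*$ is $E_j^\perp$. Therefore $Q_L\cap E_j$ spans $E_j$, and $Q'_L\cap E_j^\perp$ spans $E_j^\perp$.

Choose finitely many vectors of $Q_L$, including bases of $\bar L$ and of all the subspaces occurring in $\mathcal F$. They generate a proper polyhedral cone $Q_0\subset Q_L$. Each $Q_0\cap E_j$ is a $j$-dimensional face of $Q_0$, cut out by elements of $Q'_L$. So $\mathcal F$ is a set of complete flags of faces of $Q_0$. In a polytope each complete flag has exactly one neighbor of each type $j$, and any two complete flags are joined by a chain of neighbors. It follows that $\mathcal F$ contains all the complete flags of $Q_0$. In particular every facet of $Q_0$ is defined by an element of $Q'_L$, whence $Q_L=Q_0$.
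\end{proof}

We now compare $Z$ with the Hilbert geometry of $C$. For $y\in C$ consider the $\cO$-module
$$L_y=\{v\in V\mid -cy\leq v\leq cy\mbox{ for some positive }c\in\cO\},$$
and let $C^\circ$ be the set of those $y$ for which $L_y$ spans $V$. Two properties are immediate.
\begin{enumerate}
\item $L_{y'}\subset t_rL_y$ if and only if $y'\leq cy$ for some $c>0$ with $\tau(c)\leq r$.
\item If $\varphi\in C^*$, the maximum of $\tau\circ\varphi$ on $L_y$ is $\tau(\varphi(y))$.
\end{enumerate}
The Hilbert pseudo-metric of $C^\circ$ is
$$d(y,y')=\inf\{\tau(cc')\mid y'\leq cy,\ y\leq c'y'\}.$$
By the first property it equals $d([L_y],[L_{y'}])$ whenever both modules are lattices. The following computation is a local version of the one made for integral polytopes in \cite{FP25}.

\begin{theorem}\label{teo:local}
Let $[L]\in Z$, and let $Q_L$ be the cone over the polytope $P$, with $m$ facets. There are $\epsilon>0$ and $\psi_1,\dots,\psi_m\in V^*$ such that the following conditions on $y\in V$ are equivalent:
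\begin{enumerate}
\item[(a)] $y\in C^\circ$ and $L\subset L_y\subset t_\epsilon L$;
\item[(b)] $\psi_i(y)>0$ and $0\leq\tau(\psi_i(y))\leq\epsilon$ for all $i$.
\end{enumerate}
The modules $L_y$ so obtained are exactly the lattices between $L$ and $t_\epsilon L$ whose class lies in $Z$. The map $L_y\mapsto(\tau(\psi_i(y)))_i$ is an order isomorphism from this set onto $T(P)\cap[0,\epsilon]^m$.

In particular the core is an $n$-manifold, locally isometric to the spaces $\pro(T(P))$.
\end{theorem}

\begin{proof}
A basis of $L$ identifies $\bar L$ with $\Bbbk^{n+1}\subset L$. Let $w_\alpha\in\Bbbk^{n+1}$ generate the extreme rays of $Q_L$, and let $\psi_i\in Q'_L$ define its facets. Choose lifts $v_\alpha\in C\cap L$ and $\varphi_i\in C^*\cap L^*$. Take $\epsilon$ so small that
$$v_\alpha-w_\alpha\in t_{-2\epsilon}L,\qquad \varphi_i-\psi_i\in t_{-2\epsilon}L^*.$$
Given a complete flag of faces $0=F_0\subset\dots\subset F_{n+1}=Q_L$, let $e_j\in C$ be the sum of the $v_\alpha$ with $w_\alpha\in F_j\setminus F_{j-1}$. Then $(e_j)$ is a basis of $L$ inducing this flag. By lemma \ref{lem:sectors} and proposition \ref{prop:polytope} we may assume that, within distance $\epsilon$ of $[L]$, the core is the union of the sectors of these bases.

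Consider first a vector $y'=\sum u_je_j$, where $u_j>0$ and $\epsilon\geq\tau(u_1)\geq\dots\geq\tau(u_{n+1})\geq0$. We claim that
\begin{equation}\label{eq:interval}
L_{y'}=\bigoplus_j u_j\cO e_j=\{v\mid \tau(\varphi_i(v))\leq\tau(\varphi_i(y'))\mbox{ for all }i\}.
\end{equation}
Call $\Lambda$ the middle term. As $0\leq u_je_j\leq y'$, we have $\Lambda\subset L_{y'}$, and $L_{y'}$ is contained in the right-hand side. For each $j$ choose a facet $i(j)$ containing $F_{j-1}$ but not $F_j$. The matrix with entries $\varphi_{i(j)}(u_le_l)/u_j$ has coefficients in $\cO$. They are units for $l=j$ and lie in $\m$ for $l<j$. So the forms $\varphi_{i(j)}/u_j$ are a basis of $\Lambda^*$. Their values at $y'$ lie in $\cO$, so the right-hand side is contained in $\Lambda$. This proves (\ref{eq:interval}).

Assume (a). Each $\varphi_i$ takes a unit value on $L\subset L_y$, so $\varphi_i(y)>0$ and $\tau(\varphi_i(y))\geq0$. Since $y\in t_\epsilon L$, we have $\tau(\varphi_i(y))\leq\epsilon$ and $\varphi_i(y)-\psi_i(y)\in\m$. This gives (b), with $\tau(\psi_i(y))=\tau(\varphi_i(y))$.

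Assume (b). The $\psi_i$ generate $L^*$, so $y\in t_\epsilon L$. Moreover $y$ lies in the extension of $Q_L$ to $\F$, hence in a cone of its barycentric subdivision. This means that $y=\sum u_j\bar e_j$ for some flag, with $u_1\geq\dots\geq u_{n+1}\geq0$. Here $\tau(u_1)\leq\epsilon$, and evaluation of the form defining $F_n$ gives $\tau(u_{n+1})\geq0$. Put $y'=\sum u_je_j$. Then $y-y'\in t_{-\epsilon}L\subset t_{-\epsilon}L_{y'}$, so that $y'/2\leq y\leq2y'$. Therefore $y\in C^\circ$ and $L_y=L_{y'}$. With (\ref{eq:interval}) this proves (a) and identifies the modules $L_y$.

Finally, $\tau(\varphi_i(y'))=\tau(u_j)$, where $j$ is the first index such that $F_j$ is not contained in the $i$-th facet. As the flag and the $u_j$ vary, these vectors fill $T(P)\cap[0,\epsilon]^m$. The correspondence preserves the order in both directions, by (\ref{eq:interval}) and the second property of $L_y$.
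\end{proof}

\section{Actions with positive systole}\label{sec:positive}

\subsection{The tropical domain}

\begin{theorem}\label{teo:global}
Suppose that $\rho:\Gamma\to SL(V)$ preserves a proper cone $C$ and has positive systole. Then $y\mapsto[L_y]$ is a distance-preserving map of $C^\circ$ onto $Z$. The lattices $L_y$, with the sum $L_y\oplus L_{y'}=L_{y+y'}$, form a tropical convex domain divided by $\Gamma$, with spectrum $\ell^+_\rho$. Moreover every bounded subset of $C^\circ$ lies in a cone generated by finitely many points of $C^\circ$.
\end{theorem}

\begin{proof}
Let $G$ be the set of $y\in C^\circ$ such that $L_y$ is a lattice with class in $Z$. By theorem \ref{teo:local} every $z\in Z$ comes from some $y\in G$, and $G$ contains the ball of some radius $\epsilon_z>0$ around $y$. As $Z/\Gamma$ is compact, finitely many orbits of the balls of radius $\epsilon_z/2$ cover $Z$. So there is $\epsilon_0>0$ such that $G$ contains its own $\epsilon_0$-neighborhood.

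Given $y,y'\in C^\circ$, the path $r\mapsto y+t_ry'$ is $1$-Lipschitz. It is at distance $0$ from $y$ for $r\ll0$, and from $y'$ for $r\gg0$. Since $G$ is not empty, $G=C^\circ$.

The lattice $L_{y+y'}$ is the smallest one of the form $L_{y''}$ containing $L_y$ and $L_{y'}$. So the sum is well defined, and it gives a semimodule whose function $D$ is that of the building. Theorem \ref{teo:local} provides the local models. The action on $Z$ is free, proper and cocompact by proposition \ref{prop:core}.

In particular closed balls of $Z$ are compact. So a bounded subset of $C^\circ$ is covered by finitely many polyhedral cones $\{y\mid \psi_i(y)\leq t_\epsilon\psi_j(y)\mbox{ for all }i,j\}$, with data as in theorem \ref{teo:local}. By that theorem these cones lie in $C^\circ\cup\{0\}$.
\end{proof}

Note that $L_{y+y'}$ can be larger than $L_y+L_{y'}$. The core is isometrically embedded in $B$, but it need not be a projective subspace.

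\subsection{Length spectra}

\begin{theorem}\label{teo:rigid}
Two tropical convex domains $X,X'$ divided by $\Gamma$, with the same spectrum $\ell^+$, are equivariantly isomorphic.
\end{theorem}

\begin{proof}
Fix non-zero $o\in X$ and $o'\in X'$. We first show that $D(o,\gamma o)-D(o',\gamma o')$ is bounded. The space $\pro(X)$ is Gromov-hyperbolic. Choose $g_1,g_2,g_3\in\Gamma$, high powers of three elements with distinct fixed points at infinity. Given $\gamma$, the Gromov product $(g_i^{-1}o\mid\gamma o)_o$ is large for at most one $i$, and the same holds for $(g_io\mid\gamma^{-1}o)_o$. For a remaining index the broken geodesic traced by the powers of $g=g_i\gamma$ has bounded backtracking, except for finitely many $\gamma$. So $d(o,go)\leq\ell(g)+c$, with $c$ independent of $\gamma$. As $D(go,o)\geq\ell^+(g^{-1})$, we get
$$D(o,go)\leq\ell^+(g)+c\leq D(o',go')+c.$$
Removing the factor $g_i$ changes only the constant, and the opposite bound is symmetric.

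We now use a tropical form of McShane's extension formula:
$$\Phi(x)=\bigoplus_{\gamma\in\Gamma}(-D(x,\gamma o))\odot\gamma o'.$$
Since $D(x,\gamma o)\geq D(o,\gamma o)-D(o,x)$, all the terms are bounded by one multiple of $o'$. As $\pro(X')$ is proper, the increasing partial sums converge to their supremum. The map $\Phi$ is equivariant and monotone, and it commutes with scalars. So it does not increase $D$. In the same way we get $\Psi:X'\to X$.

The induced maps between $\pro(X)/\Gamma$ and $\pro(X')/\Gamma$ are homotopy equivalences of closed manifolds, hence surjective. A surjective $1$-Lipschitz self-map of a compact metric space is an isometry. So $\Psi\Phi$ induces an isometry of $\pro(X)/\Gamma$, and therefore of the geodesic space $\pro(X)$. It follows that $\Phi$ preserves $D(x,y)+D(y,x)$. It increases neither term, so it preserves $D$. Being surjective, it is an order isomorphism.
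\end{proof}

\subsection{Real structures}

We will use twice a gluing construction that goes back to Macbeath \cite{Ma64}. Let $\Gamma$ act on a manifold, let $U$ be a connected open subset, and let $\Sigma\ni1$ be a finite symmetric subset of $\Gamma$. Suppose that
\begin{enumerate}
\item[$(*)$] $\gamma U\cap U=\emptyset$ for $\gamma\in\Sigma^2\setminus\Sigma$, and the $\sigma\in\Sigma$ with $\sigma U\cap U\neq\emptyset$ generate $\Gamma$.
\end{enumerate}
In $\Gamma\times U$ identify $(\gamma\sigma,y)$ with $(\gamma,\sigma y)$ whenever $\sigma\in\Sigma$ and $y,\sigma y\in U$. By $(*)$ this is an equivalence relation. It has closed graph and open quotient map. The quotient $\widehat U$ is thus a connected Hausdorff manifold. The group $\Gamma$ acts properly on it, and $(\gamma,y)\mapsto\gamma y$ is an equivariant local homeomorphism.

\begin{theorem}\label{teo:converse}
Let $\rho:\Gamma\to SL_{n+1}(\F)$ have positive systole. Then $\rho\in\cD_\F$ if and only if $\rho$ preserves a proper cone. In this case $\ell^+_\rho$ is a boundary spectrum.
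\end{theorem}

\begin{proof}
By lemma \ref{lem:points} it is enough to assume that $\rho$ preserves a proper cone $C$ and to prove that $\rho\in\cD_\F$. We will find finitely many semi-algebraic conditions that hold for $\rho$ and that, over $\R$, imply membership in $\cD$.

By theorem \ref{teo:global} there is a polyhedral cone $K\subset C^\circ\cup\{0\}$ whose translates cover $C^\circ$. There is a second one whose interior $U$ contains the $1$-neighborhood of $K\setminus\{0\}$. The set $U$ is bounded and $Z$ is proper, so $\Sigma=\{\gamma\mid\gamma U\cap U\neq\emptyset\}$ is finite. It generates $\Gamma$, because any two points of $C^\circ$ are joined by a chain with steps shorter than $1$. Thus:
\begin{enumerate}
\item $K$ is a closed proper polyhedral cone, $U$ is the interior of another one, and $K\setminus\{0\}\subset U\subset\Sigma K$.
\item Condition $(*)$ holds, and no element of $\Sigma\setminus\{1\}$ fixes a ray of $U$.
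\end{enumerate}
We claim that also:
\begin{enumerate}
\item[3.] There is a positive semi-algebraic $C^2$ function $g$ on $U$, homogeneous of degree $1$, such that $g(\sigma y)=g(y)$ whenever $\sigma\in\Sigma$ and $y,\sigma y\in U$, and such that $dg\otimes dg-g\,\mathrm{Hess}\,g$ is positive definite.
\end{enumerate}

Take a basis of $V^*$ contained in $C^*$, and add to each element the sum of all. We get a basis $(\varphi_i)$ whose elements are within a factor $2$ of each other on $C$. Let $\Lambda$ be the lattice generated by the dual basis. Then $\tau(\varphi_i(y))=D(\Lambda,L_y)$ for $y\in C^\circ$. Put
$$h(y)=\sum_{\gamma\in\Gamma}\max\Big(0,\ \prod_i\varphi_i(\gamma y)^{-1}-1\Big)^3.$$
Fix $c>0$ in $\F$. For $y\in U$ with $\varphi_1(y)\geq c$, the lattice $L_y$ contains a fixed multiple of $\Lambda$. So $\tau(\varphi_i(\gamma y))\geq D(\Lambda,\gamma\Lambda)-\mathrm{const}$. By Cramer's rule $D(\Lambda,\gamma\Lambda)\geq d(\Lambda,\gamma\Lambda)/(n+1)$, which tends to infinity with $\gamma$. Hence on this region $h$ is a finite sum, and it is semi-algebraic.

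The function $h$ is invariant and $C^2$. Where it is positive, it has positive definite Hessian and negative radial derivative. Each ray of $U$ therefore meets the level set $h=1$ exactly once. This happens at a point where $\prod\varphi_i(y)\geq1/2$, so within one region as above. Define $g$ by $h(y/g(y))=1$. Then $\mathrm{Hess}\,g$ has the radial direction in its kernel and is negative definite on $\ker dg$. This proves the claim.

The objects $K,U,g$ are defined by fixed formulas with parameters in $\F$. Let $S$ be the semi-algebraic set of representations for which some choice of parameters makes 1, 2, 3 true. We have $\rho\in S_\F$, so it suffices to prove that $S\subset\cD$ over $\R$.

Take a real solution and form the affine manifold $\widehat U$. By 1 and 2 the group generated by $\Gamma$ and the homothety of ratio $2$ acts on it freely, properly and cocompactly. By 3 the quotient carries the closed $1$-form $-d\log g$, whose covariant derivative is positive definite. This property persists after smoothing. Koszul's theorem \cite{Ko65} says that the developing map of a compact affine manifold with such a form is a diffeomorphism onto a convex open set containing no line. The developing map factors through $\widehat U\to\R^{n+1}$. So this map is an equivariant diffeomorphism onto the interior of a proper cone. As $\Gamma$ acts freely and properly on $\widehat U$, the representation lies in $\cD$.
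\end{proof}

\section{Stabilizers}\label{sec:stab}

We write $\cd$ for cohomological dimension. A non-cyclic subgroup of $\Gamma$ has no non-trivial nilpotent normal subgroup. The first step of the next proof is a limit argument of the kind used in \cite{Be05,CT}.

\begin{proposition}\label{prop:blocks}
Let $H\subset\Gamma$ be finitely generated and non-cyclic. Let $\bar\rho$ be a limit of restrictions to $H$ of elements of $\cD$, and suppose that it has $r$ composition factors. Then $\cd H\leq n+1-r$. If equality holds, exactly one factor $E$ is not a line, and $H$ acts freely, properly and cocompactly on a properly convex domain of $\pro(E)$.
\end{proposition}

\begin{proof}
By lemma \ref{lem:base}, suitable conjugates of the approximating representations subconverge to a representation preserving a proper cone. It has the character of $\bar\rho$, hence the same semisimplification $\rho^{ss}$. The latter is again a limit of discrete faithful representations. Such a limit is discrete and faithful when the group has no non-trivial nilpotent normal subgroup \cite{GM87}.

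Call a composition factor \emph{positive} if $H$ preserves a proper cone in it. We claim that, for a representation preserving a proper cone $C$, the spectral radius of each element is attained on a positive factor. We argue by induction on the dimension, the irreducible case being trivial. By the Perron--Frobenius theorem the spectral radius has an eigenvector in $C$ and an eigencovector in $C^*$. Let $W$ be an invariant subspace, neither zero nor the whole space.

If $W$ meets the interior of $C$, the eigencovector is non-zero on $W$, and we pass to $(W,W\cap C)$. Otherwise $G=W^\perp\cap C^*$ is not zero. The eigenvector then lies in the face $F=G^\perp\cap C$, or has non-zero image in the quotient by $G^\perp$, which is dual to the span of $G$. The span of $F$ and this quotient both have smaller dimension and carry invariant proper cones. The claim follows.

Let $\rho^+$ be the sum of the positive factors $E_i$. The trace form is non-degenerate on the algebra spanned by $\rho^{ss}(H)$. So there are a finite set $S\subset H$ and constants $c,c'$ with
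$$\|\rho^{ss}(\gamma)\|\leq c\max_{g\in S}|\tr\rho^{ss}(g\gamma)|\leq c'\|\rho^+(\gamma)\|.$$
Hence $\rho^+$ is discrete and faithful. If $\gamma_j\to1$ in $\prod PGL(E_i)$, the commutators of $\gamma_j$ with the generators of $H$ tend to $1$ under $\rho^+$. Then $\gamma_j$ is eventually central, hence trivial. It follows that $H$ acts freely and properly on a product $\prod\Omega_i$ of properly convex domains $\Omega_i\subset\pro(E_i)$. This is a contractible manifold of dimension $\sum(\dim E_i-1)\leq n+1-r$, which gives the inequality.

If equality holds, the action is cocompact and the other factors are lines. A non-trivial element of $H$ is a Morse element of $\Gamma$, hence of $H$ \cite[section 3]{DMS10}. So $H$ is not quasi-isometric to a product of two unbounded geodesic spaces, and exactly one $\Omega_i$ is not a point.
\end{proof}

\begin{theorem}\label{teo:stab}
Let $\rho\in\cD_\F$. Let $H\subset\Gamma$ be finitely generated and non-cyclic, and suppose that it fixes pointwise a $d$-dimensional convex subset of an apartment. Then $\cd H\leq n-d$. If equality holds, $H$ is the fundamental group of a closed convex projective $(n-d)$-manifold. In particular $d\leq n-2$.
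\end{theorem}

\begin{proof}
An element of $SL(V)$ fixing the class of a lattice fixes the lattice. Take $[L]$ in the relative interior of the convex set, and a basis of $L$ defining the apartment. A generic nearby point of the set has at least $d+1$ distinct coordinates. As in lemma \ref{lem:sectors}, the reduction $\bar\rho$ of $\rho|_H$ on $\bar L$ is then block triangular, with at least $d+1$ blocks.

Let $S$ be the semi-algebraic set of restrictions to $H$ of elements of $\cD$, and let $\overline S$ be its closure. Then $\bar\rho\in\overline S_\Bbbk$. Otherwise a ball around $\bar\rho$ with radius in $\Bbbk$ would miss $S_\Bbbk$, hence $S_\F$, while containing $\rho|_H$. By transfer $\overline S$ has a real point of the same block triangular form, and we apply proposition \ref{prop:blocks} to it. The last assertion holds because $\cd H\geq1$ and a closed $1$-manifold has cyclic fundamental group.
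\end{proof}

\section{Boundary points}\label{sec:boundary}

\subsection{Points with positive systole}

\begin{theorem}\label{teo:main}
Let $\rho_k$ be the holonomies of convex projective structures on $M$, with Hilbert metrics $d_k$ and entropies $h_k$. Suppose that $s_k\to\infty$ and that $\ell^+_{\rho_k}/s_k$ converges pointwise to a function $\ell^+$ with positive systole. Then:
\begin{enumerate}
\item There is a tropical convex projective structure on $M$ with spectrum $\ell^+$. Its domain is unique up to equivariant isomorphism.
\item The spaces $(M,d_k/s_k)$ converge to it in the Gromov--Hausdorff sense.
\item The ratio $\ell_{\rho_k}(\gamma)/(s_k\ell(\gamma))$ tends to $1$ uniformly in $\gamma\neq1$, and $s_kh_k$ tends to the entropy of the tropical structure.
\end{enumerate}
\end{theorem}

\begin{proof}
Uniqueness is theorem \ref{teo:rigid}. So it is enough to prove the other statements along an arbitrary non-principal ultrafilter $\omega$.

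\emph{The ultralimit.} Let $C_k$ be the invariant cones, with domains $\Omega_k$. By lemma \ref{lem:base} we may assume that the pointed cones $(C_k,o_k)$ stay in a compact set, and that the generators of $\Gamma$ have norm $e^{O(s_k)}$. Let $\F$ be the Robinson field of $\omega$ and $(s_k)$. It consists of the real sequences with
$$\tau(x)=\lim_\omega\frac{\log|x_k|}{s_k}<+\infty,$$
modulo those with $\tau(x)=-\infty$. The $\rho_k$ define a representation $\rho$ over $\F$ with $\ell^+_\rho=\ell^+$. The sequences of vectors of $C_k$ define an invariant proper cone $C$.

The points of $C^\circ$ are represented by the sequences with $e^{-cs_k}o_k\leq y_k\leq e^{cs_k}o_k$ for some $c\in\R$. A sequence representing $0$ is negligible with respect to such a $y_k$. So an inequality $y'\leq ay$ in $C^\circ$ implies $y'_k\leq2a_ky_k$ for $\omega$-almost all $k$. Thus the Hilbert pseudo-metric of $C^\circ$ is the limit of $d_k/s_k$, as in \cite{FP25}. By theorem \ref{teo:global} the ultralimit of the pointed $\Gamma$-spaces $X_k=(\Omega_k,d_k/s_k,o_k)$ is the core $Z$ of $\rho$, with a base point $o$.

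\emph{The quotients.} We must exclude that long words of $\Gamma$ move $o_k$ a bounded distance in $X_k$. Let $\Delta$ be the diameter of $Z/\Gamma$ and let $R>2\Delta+2$. Let $U_k\subset X_k$ be the open ball of radius $R$ around $o_k$, and put $\Sigma=\{\gamma\mid d(o,\gamma o)\leq2R\}$, a finite set. For $\omega$-almost all $k$ the pair $(U_k,\Sigma)$ satisfies $(*)$. Also every point of $U_k$ is within $\Delta+1$ of $\Sigma o_k$, since a sequence of exceptions would define a point of $Z$ too far from $\Gamma o$.

Every point of $\widehat U_k$ therefore has a neighborhood that maps homeomorphically onto the unit ball around its image in $X_k$. So $\widehat U_k\to X_k$ is a covering, hence a homeomorphism. Consequently the orbit $\Gamma o_k$ is $(\Delta+1)$-dense in $X_k$, and every element of $\Gamma$ that moves $o_k$ less than $2R$ belongs to $\Sigma$. As $Z$ is proper, the balls of $X_k$ converge to those of $Z$ along $\omega$. It follows that $X_k/\Gamma$ converges to $Z/\Gamma$.

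\emph{The lengths.} Write $|\gamma|_k$ and $|\gamma|$ for the displacements of the base points in $X_k$ and $Z$. For $\omega$-almost all $k$ they differ by at most $1$ whenever one of them is less than $2R$. Cutting a geodesic into pieces of length at most $R$, we get
$$|\gamma|\leq\Big(\frac{|\gamma|_k}{R}+1\Big)(R+2\Delta+3)\quad\mbox{for all }\gamma\in\Gamma,$$
and the same inequality with the roles exchanged. As $R$ is arbitrary, this gives statement 3.

\emph{The topological type.} It remains to identify $Z/\Gamma$ with $M$. Fix a small $\epsilon>0$. Choose an invariant $\epsilon$-dense subset of $Z$ with finitely many orbits, and approximating orbits in $X_k$. For $\omega$-almost all $k$ both nets are $2\epsilon$-dense, and corresponding distances differ by less than $\epsilon$ whenever one of them is less than $1$. Take invariant partitions of unity subordinate to the $3\epsilon$-balls around the nets. Convex combinations in $C_k$ and tropical combinations in $Z$ give continuous equivariant maps $Z\to X_k$ and $X_k\to Z$. Balls are convex on both sides. So both compositions are $O(\epsilon)$-close to the identity, and segments give equivariant homotopies whose tracks, measured in $Z$, have diameter $O(\epsilon)$.

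Thus $M\to Z/\Gamma$ is an $O(\epsilon)$-homotopy equivalence inducing the identity on $\Gamma$. The $\alpha$-approximation theorem says that, for a fixed closed $n$-manifold $N$ and small $\delta$, every $\delta$-homotopy equivalence from a closed $n$-manifold to $N$ is homotopic to a homeomorphism. It is proved in \cite{CF79} for $n\geq5$ and in \cite{FW91} for $n=4$. For $n\leq3$ every homotopy equivalence between our manifolds is homotopic to a homeomorphism, by the topology of surfaces, or by geometrization and Mostow rigidity.
\end{proof}

\begin{corollary}
The points with positive systole form an open subset of the boundary of the space of convex projective structures on $M$.
\end{corollary}

\begin{proof}
Let $\ell_j\to\ell$ pointwise in the cone over the boundary, where $\ell$ has positive systole. Suppose that $\ell_j(\gamma_j)\to0$ for some $\gamma_j\neq1$. Choose $\rho_j$ and $s_j\geq j$ such that $\ell_{\rho_j}/s_j$ is within $1/j$ of $\ell_j$ on $\gamma_j$ and on the first $j$ elements of $\Gamma$. A subsequence contradicts statement 3 of the theorem.
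\end{proof}

\subsection{Ideal points of curves}

Put $K=\R((t))$, and embed it in the field of generalized power series $\F=\R((t^\R))$, for which $\Bbbk=\R$. The apartments of the bases of $K^{n+1}$ form the simplicial building $B_K\subset B$. A semi-algebraic arc in $\cD$ with unbounded character gives, after reparametrization, an \new{ideal point}: a representation $\rho\in\cD_\F$ with values in $SL_{n+1}(K)$ and with $\ell^+_\rho\neq0$. The corresponding points are dense in the boundary \cite{BIPP23}.

As $B_K$ is contractible, the fundamental class of $M$ is an element of the equivariant homology $H_n^\Gamma(B_K;\Z/2)=H_n(\Gamma;\Z/2)$. It comes from some invariant subcomplex with finitely many orbits of simplices. We call a minimal such subcomplex a \new{dual complex} of $\rho$.

\begin{theorem}\label{teo:curves}
Let $W$ be a dual complex of an ideal point $\rho$.
\begin{enumerate}
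\item Every maximal simplex of $W$ has dimension $d\geq1$. If $d<n$, its stabilizer is the fundamental group of a closed convex projective $(n-d)$-manifold. If $d=n$, its stabilizer is trivial or cyclic.
\item The set of points of $W$ with trivial stabilizer is the core of $\rho$. The link of a vertex with trivial stabilizer is the barycentric subdivision of the boundary of a convex $n$-polytope.
\item If the arc consists of structures on $M$ and $\ell_\rho(\gamma)>0$ for all $\gamma\neq1$, then $W/\Gamma$ is homeomorphic to $M$.
\end{enumerate}
\end{theorem}

\begin{proof}
All homology has coefficients in $\Z/2$. Let $\sigma$ be a maximal simplex of $W$, of dimension $d$. Its stabilizer $\Gamma_\sigma$ fixes it pointwise. Remove the orbit of its interior to get a subcomplex $W'$. In the exact sequence
$$H_n^\Gamma(W')\longrightarrow H_n^\Gamma(W)\longrightarrow H_{n-d}(\Gamma_\sigma)$$
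a lift of the fundamental class has non-zero image, by minimality. So $H_{n-d}(\Gamma_\sigma)\neq0$. If $d=0$, then $\Gamma_\sigma$ has finite index in $\Gamma$, contradicting $\ell^+_\rho\neq0$. If $d\geq n-1$, then $\Gamma_\sigma$ is trivial or cyclic by theorem \ref{teo:stab}, and it is non-trivial for $d=n-1$.

Let $d\leq n-2$, and let $\bar\rho$ be the reduction of $\rho|_{\Gamma_\sigma}$, as in the proof of theorem \ref{teo:stab}. Choose a finitely generated $H\subset\Gamma_\sigma$ that carries a non-zero class of $H_{n-d}(\Gamma_\sigma)$ and spans the same matrix algebra as $\Gamma_\sigma$. Every finitely generated $H'$ with $H\subset H'\subset\Gamma_\sigma$ is then in the equality case of proposition \ref{prop:blocks}, with the same factor $E$. It acts cocompactly on a domain $\Omega\subset\pro(E)$. This is the only properly convex domain preserved by $H$ \cite{Ve70}, so $\Gamma_\sigma$ preserves $\Omega$.

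The group $\Gamma_\sigma$ is discrete in $PGL(E)$. Otherwise take $\gamma\neq1$ close to the identity. The group $\langle H,\gamma\rangle$ is discrete, so by the Zassenhaus lemma $\gamma$ and $h\gamma h^{-1}$ generate a nilpotent group, for each generator $h$ of $H$. This would put $H$ in the maximal cyclic subgroup containing $\gamma$. Hence $\Omega/\Gamma_\sigma$ is a closed manifold, and statement 1 follows.

A point of $B_K$ lies in $B_+$ exactly when its stabilizer is trivial. We can compute the core with a map (\ref{eq:map}) into $B_K$. For an $n$-simplex $\sigma$ of $B_K$ with trivial stabilizer, the image of the fundamental class in $H_0(\Gamma_\sigma)$ is the degree of this map over $\sigma$. So $\sigma\subset W$ if and only if its interior lies in the core. By statement 1 every point of $W$ with trivial stabilizer lies in such a simplex. With proposition \ref{prop:polytope} this gives statement 2.

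In statement 3 the systole is positive, as $\ell_\rho$ takes values in $\frac1{(n+1)!}\Z$. So $W$ is the core, and we apply theorems \ref{teo:global}, \ref{teo:rigid} and \ref{teo:main}.
\end{proof}

The two extreme cases are a tree, as for bending along a totally geodesic hypersurface, and a triangulation of $\widetilde M$, as for the examples of subsection \ref{subsec:examples}.

Some questions remain open. We have not determined the structure of a dual complex along its non-maximal simplices with infinite stabilizer, and we do not claim that it is unique when such simplices occur. For $n\geq3$ we do not know whether there are boundary points analogous to irrational measured laminations. For $n\geq5$ we know no example with positive systole. By theorem \ref{teo:main} such an example would give a closed manifold with hyperbolic fundamental group and a piecewise flat metric with finite linear holonomy.

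\end{document}
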